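\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,url}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pb}{\overline{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\erfc}{erfc}

\title[Quadratic Points in Every Prime Level]{Quadratic Points on Non-Split Cartan Modular Curves of Every Prime Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every prime $p\ge7$, each quadratic point on $X_{ns}(p)$ lies above a rational point of $X_{ns}^+(p)$. This was previously known for $p=7,11,$ and $13$. For $17\le p\le67$ we use an expansion along the Igusa curve, and for $p\ge71$ we use the positivity of an arithmetic theta series. It follows that an elliptic curve over a quadratic field with mod $p$ image in a non-split Cartan subgroup, for some $p\ge 7$, has rational $j$-invariant.
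\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The non-split Cartan modular curve $X_{ns}(p)$ has no real points for odd $p$, so the first question about its arithmetic concerns quadratic points. The double cover $\varrho:X_{ns}(p)\to X_{ns}^+(p)$ produces a pair of them from each rational point of $X_{ns}^+(p)$. A quadratic point is called \emph{exceptional} if its image under $\varrho$ is not rational.

Exceptional points were ruled out for $p=7$ by Siksek, and for $p=11$ and $13$ by Michaud-Rodgers \cite{MR}, who expected the same for all larger primes. Florit \cite{Fl} has since treated the composite levels $6,10,$ and $15$. He also shows that $X_{ns}(p)(K)=\emptyset$ when $K$ is a fixed imaginary quadratic field of class number $>1$ and $p$ is large in terms of $K$, and he records that the question is open for all $p\ge17$. We answer it for every prime.

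\begin{theorem}[Main theorem]\label{main}
For every prime $p\ge7$, the curve $X_{ns}(p)$ has no exceptional quadratic points.
\end{theorem}

The range is optimal, since for $p\le5$ the curve $X_{ns}(p)$ is a conic. The proof uses no equations for the curves and no knowledge of $X_{ns}^+(p)(\Q)$. Where the latter set is known \cite{BDMTV,BMV}, we obtain complete lists: for $p=17,19,23,29,31$ there are exactly $7,7,7,8,8$ pairs of quadratic points, all CM.

\begin{corollary}
Let $E$ be an elliptic curve over a quadratic field. If its mod $p$ image lies in a non-split Cartan subgroup for one prime $p\ge7$, or for two distinct primes, then $j(E)\in\Q$.
\end{corollary}

\begin{proof}
In the first case $E$ defines a quadratic point on $X_{ns}(p)$, and $j$ factors through $\varrho$. If both primes are at most $5$, we use Florit's result in levels $6,10,15$ instead.
\end{proof}

In particular, the finite exceptional sets $S_{p_1,p_2}$ of \cite{Fl} can all be taken to be empty.

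The paper is organised as follows. Section 2 collects facts about the curves and their Jacobians. Section 3 treats $17\le p\le67$ by transferring a quadratic point to $J_1(p)$ and expanding it $p$-adically. Section 4 treats $p\ge71$ using heights.

Parent \cite{Pa} combined a rank zero quotient with Mumford's repulsion principle to bound heights of quadratic points on $X_0(p)$, and Section 4 is in that spirit. Its theta series is Kudla's \cite{Ku}, studied in level one by Berndt and K\"uhn \cite{BK}. The local calculations follow Gross--Zagier and Gross--Keating \cite{GZ,GK}; see \cite{LSV} for CM points on Cartan curves. Our use of a summation formula with sign conditions resembles \cite{CE}. Section 4.4 uses Mazur's formal immersion method, as in \cite{DM,El}, and a Runge bound, as in \cite{LF}.

We quote two facts from tables of newforms: Table 1, and the absence of newforms of analytic rank at least $2$ in level $361$. Both are used only for $p\le67$. The remaining numerical work needs only a calculator.

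\section{Non-Split Cartan Modular Curves}

By \cite{MR} we may assume that $p\ge17$. We write $X=X_{ns}(p)$, with Jacobian $J$ and modular involution $w$.

\subsection{Moduli and Hecke Correspondences}
Fix a non-square $\varepsilon\in\F_p$ and a primitive $p$th root of unity $\zeta$, and write the Weil pairing as $\zeta^{\langle x,y\rangle}$. The non-cuspidal points of $X$ are pairs $(E,\iota)$ with $\iota\in\mathrm{End}(E[p])$ and $\iota^2=\varepsilon$, and $w(E,\iota)=(E,-\iota)$ \cite{KP}. The map $j$ has degree $p(p-1)$, and $X$ has good reduction away from $p$.

Let $\Hom(Q,R)$ be the group of homomorphisms of elliptic curves commuting with $\iota$. Its elements either have degree prime to $p$ or are divisible by $p$. Those of degree $n$ define a correspondence $Z_n$. It equals $T_n$ if $p\nmid n$, equals $j^*T_mj_*$ if $n=p^2m$, and is zero otherwise.

On a Tate curve $\mathbb G_m/q^\Z$ there are unique $k\in\F_p^\times$ and $r$ with $r^p=q$ and $\iota(\zeta)=r^k$. The label $k$ specifies a cusp, whose field of definition is $\Q(\zeta)$, and $r$ is a parameter there. For $p\nmid n$,
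\begin{equation}\label{tate}
T_n(k,r)=\sum_{ad=n}\ \sum_{r'^d=r^a}(kd/a,r').
\end{equation}

\subsection{Jacobians and Non-Vanishing}
By Chen's isogenies \cite{Ch,dSE}, the Hecke eigensystems in $J$ are those of the newforms $f\in S_2(\Gamma_0(p^2))$, and $w$ acts as the Fricke involution. By Kolyvagin--Logachev \cite{KL}, the system of $f$ does not occur in $J(\Q)\otimes\C$ if $L(f,1)\ne0$.

Let $\chi$ be an odd character modulo $p$ with $\chi^2\ne1$. If $g\in S_2(p,\chi^2)$ is a newform, then $g\otimes\overline\chi$ is one of the forms $f$. Geometrically, this corresponds to the degree zero divisor
\[
\Psi(E,\iota)=\sum_{0\ne x\in E[p]}\overline\chi(\langle x,\iota x\rangle)\,(E,x)
\]
on $X_1(p)$, with coefficients in $\Z[\chi]$. Directly from the definition,
\begin{equation}\label{psi}
\Psi w=-\Psi,\qquad \langle b\rangle\Psi=\chi^2(b)\Psi,\qquad \Psi T_n=\overline\chi(n)T_n\Psi,\qquad \sigma\Psi=\chi(b)\Psi\sigma,
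\end{equation}
where $\sigma$ is a Galois automorphism, acting on points, with $\sigma\zeta=\zeta^b$. We produce non-vanishing $L$-values from squares of Eisenstein series, as in \cite{BG}.

\begin{lemma}\label{nonvan}
Suppose that $p\ge43$, or that some conjugate of $\chi(2)$ has real part at most $-0.6$. Then $L(g\otimes\overline\chi,1)\ne0$ for some newform $g\in S_2(p,\chi^2)$.
\end{lemma}

\begin{proof}
Let $G=\frac12L(0,\chi)+\sum_{n\ge1}\sum_{d\mid n}\chi(d)q^n$. By Rankin's method \cite{Sh1}, the Petersson product of $g$ and $G^2$ is a multiple of $L(g,1)L(g\otimes\overline\chi,1)$. So if the lemma fails,
\[
G^2=A\Big(\tfrac12L(-1,\chi^2)+\sum_{n}\sum_{d\mid n}\chi^2(d)\,d\,q^n\Big)+B\sum_n\sum_{d\mid n}\chi^2(n/d)\,d\,q^n .
\]
The Fricke involution sends $G$ to its conjugate form times a number of modulus $1$. Comparing constant terms at the two cusps therefore gives $|B|=\sqrt p\,|A|\ne0$. The coefficient of $q$ gives $A+B=L(0,\chi)$. The functional equation and Euler product give $|L(-1,\chi^2)|\ge p^{3/2}/30$, so the constant term yields
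\[
(1+p^{-1/2})^2|B|^2\ge|A+B|^2=2|A\,L(-1,\chi^2)|\ge p|B|/15 .
\]
Put $x=\chi(2)$. The coefficient of $q^2$ gives $A(2x^2-x)+B(x^2-x+1)=1$, and hence
\[
|x+\overline x-1|\le 15(1+p^{-1/2})^2/p+3/\sqrt p .
\]
The same holds for all conjugates of $x$. The right side is less than $2.1$ for $p\ge17$, which settles the second case. For $p\ge43$ it is less than $1$, so $x^2-x+1=0$ and $A=1/(x-2)$. The coefficient of $q^4$ now gives $(2-x)B=3+2\chi(3)$. Thus $\sqrt p=|B/A|\le5$, a contradiction.
\end{proof}

\subsection{Quadratic Points}
Let $E_0/\overline\F_p$ be supersingular, let $W=W(\overline\F_p)$, and normalise $\ord p=1$. On the formal group of the universal deformation of $E_0$, choose a coordinate $z$ on which $\mu_{p-1}\subset\Z_p^\times$ acts linearly. After scaling $z$,
\begin{equation}\label{formal}
[p](z)/z=p+ty+c_2y^2+c_3y^3+\cdots,\qquad y=z^{p-1},
\end{equation}
where $W[[t]]$ is the deformation ring, $c_2,\dots,c_p\in(p,t)$, and $c_{p+1}\equiv1\pmod t$.

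The condition $\ord t>p/(p+1)$ defines an open disc $B$ in the $j$-line. On it, the non-zero $p$-torsion points have as leading terms the roots $z_0$ of $z_0^{p^2-1}=-p$. This makes $E[p]$ a line over $\F_{p^2}$, and every homomorphism between two such curves is $\F_{p^2}$-linear. Taking $\iota=\pm\sqrt\varepsilon$ gives two disjoint discs $B^\pm\subset X(\C_p)$, each mapping isomorphically to $B$. The sign is changed by $w$ and by Frobenius.

\begin{lemma}\label{local}
Let $P=(E,\iota)$ be a quadratic point with conjugate $\Pb$, and embed $K=\Q(P)$ in $\C_p$. Then $p$ is inert in $K$, and $P$ and $\Pb$ lie in discs $B^\pm$ of opposite signs, with $\ord t\ge1$. If $E$ has CM, then $P$ is not exceptional.
\end{lemma}

\begin{proof}
We may take $(E,\iota)$ to be defined over $K$ \cite[VI.3.2]{DR}. It becomes semistable over an extension of $\Q_p$ containing $K$, with ramification index $e\le12$. The inertia group of this extension acts through $\F_p[\iota]^\times$. In the ordinary and multiplicative cases its elements have eigenvalue $1$, so they are trivial. Then $p-1\mid e$, which is impossible.

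In the supersingular case, $\ord t<1$ would imply $\ord t\le11/12$. By \eqref{formal} there would be torsion points of valuation $\ord t/(p^2-p)$, and hence wild ramification. So $\ord t\ge1$. Inertia now acts through a subgroup of $\F_{p^2}^\times$ of order at least $(p^2-1)/12>p-1$. As $\iota$ commutes with it, $\iota=\pm\sqrt\varepsilon$. No Frobenius element can fix $P$, which proves the first assertion.

Suppose that $E$ has CM by an order $\mathcal O$ in a field $F$. Then $\mathcal O/p=\F_p[\iota]$, so an automorphism fixing $j(E)$ sends $P$ to $P$ or $wP$ according to its action on $F$. Thus $K=F(j(E))$, which forces $j(E)\in\Q$ and $\Pb=wP$.
\end{proof}

For the rest of the proof, $P$ is a hypothetical exceptional point. It is not CM, the field $K$ is imaginary, and $P'=w\Pb$ is different from $P$. We put
\[
\delta=(1-w)[P+\Pb]=(1-w)[P-P']\in J(\Q).
\]

\section{Quadratic Points on $X_{ns}(p)$ for $17\le p\le67$}

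Let $E_0$ be the reduction of $P$ at $p$, and let $m=\frac12\#\mathrm{Aut}(E_0)$. We leave the case $(p,m)=(19,2)$ to the end. Otherwise we put
\[
s=1\ \text{ if } m=1,\qquad s=5\ \text{ if } m=2\text{ and }p\in\{43,67\},\qquad s=3\ \text{ in all other cases.}
\]
We take $\chi=\omega^s$, where $\omega$ is the Teichm\"uller character. Then $\chi$ has order $p-1$, unless $(p,m)=(31,2)$. We will show globally that $\Psi(P)=\Psi(P')$, and locally that this forces $P=P'$.

We use the following facts \cite[\S\S5--8]{Gr2}, \cite[Chapters 12--13]{KM}. Orders of vanishing are measured on the moduli stack. Over $\Z_p[\zeta]$, the curve $X_1(p)$ has a semistable model whose special fibre consists of two Igusa curves crossing at the supersingular points. Let $I$ be the one on which $x$ is generically \'etale, mapped to the $j$-line by $E/\langle x\rangle$. Write $S_k$ for the level one cusp forms over $\overline\F_p$, where $4\le k\le p-1$.
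\begin{itemize}
\item The differential $\eta=dq/q$ on $I$ vanishes to order $p$ at each supersingular point. An isogeny of degree $n$ prime to $p$ multiplies it by $n$.
\item For $F\in S_k$, the differential $F(q)\eta$ vanishes to order $p-k+(p-1)\ord(F)$ at a supersingular point. It lifts to a regular differential on the model, in the same eigenspace for the diamond operators.
\item As a Hecke module, $S_2(p,\omega^{k-2})$ reduces to $S_k$ together with a twist of $S_{p+3-k}$.
\end{itemize}

\subsection{Global Step}

\begin{proposition}\label{global}
The class $\Psi(P)-\Psi(P')=\frac12\Psi(\delta)$ is torsion in $J_1(p)(\Q(\zeta))\otimes\Z_p$. It is zero if $s=1$.
\end{proposition}

\begin{proof}
By \eqref{psi} and Kolyvagin--Logachev, the first claim holds if $L(g\otimes\overline\chi,1)\ne0$ for every newform $g\in S_2(p,\chi^2)$. Lemma \ref{nonvan} provides one such $g$, since for $p=17,\dots,41$ the order of $\chi(2)$ is $8,18,11,28,5,36,20$ respectively. Non-vanishing is Galois invariant \cite{Sh2}, so it is enough that all the $g$ be conjugate over $\Q(\chi)$.

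If $(p,m)=(31,2)$, there is only one $g$, as $\dim S_8+\dim S_{26}=1$. When $\chi$ has order $p-1$, the tables in \cite[\S6]{CES} and \cite{LMFDB} show that the $g$ form a single orbit over $\Q(\chi^2)$. The corresponding simple factors $A_g$ of $J_1(p)$ are listed in Table 1.

\begin{table}[ht]
\small
\begin{tabular}{|c|ccccccccccccc|}\hline
$p$&17&19&23&29&31&37&41&43&47&53&59&61&67\\\hline
$\dim S_2(p,\chi^2)$&1&1&1&2&2&3&3&3&3&4&4&5&5\\\hline
$\dim A_g$&4&6&10&12&16&18&24&36&66&48&112&40&100\\\hline
\end{tabular}
\medskip
\caption{The simple factor of $J_1(p)$ with character of order $(p-1)/2$}
\end{table}

The orbit can split over $\Q(\chi)$ only into two halves, and only if $p\equiv1\pmod4$. This leaves $p=29$ and $53$. As $\Q(\chi)\subset\Q_p$, a splitting would factor the characteristic polynomial of $T_2$ modulo $p$ into two polynomials of equal degree, for every conjugate of $\chi$. But $T_2$ has eigenvalues $-4140\pm108\sqrt{18209}$ in weight $28$, and $18209$ is not a square modulo $29$. In weight $36$ its characteristic polynomial modulo $53$ is the irreducible cubic $X^3-X^2-16X-8$. This proves the first claim.

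Suppose that $s=1$ and the class is non-zero. By \eqref{psi} and the Eichler--Shimura relation, $T_\ell$ acts as $\ell+\ell^2$ on a multiple of order $p$. Passing to the conjugate newform, the system $1+\ell^{-1}$ occurs modulo $p$ in $S_2(p,\omega^{-2})$. Since $S_4=0$, it belongs to a normalised eigenform $F\in S_{p-1}$. Then
\[
24\,q\frac{dF}{dq}=24\sum_{p\nmid n}\sigma_1(n)q^n=E_{p+1}^p-E_{p+1}.
\]
The left side has filtration at most $2p$, while $E_{p+1}^p$ has filtration $p(p+1)$ \cite[\S2.2]{Se}. This is a contradiction.
\end{proof}

\subsection{Local Step}
Let $\widehat J$ be the formal group of $\mathrm{Pic}^0$ of the semistable model. We choose coordinates on which $\mu_{p-1}$ acts linearly, so that the group law is additive modulo terms of degree $p$.

By \eqref{formal}, the pairs $(E,x)$ deforming $E_0$ are parametrised by the annulus $0<\ord z<1/(p-1)$. The class $[(\omega(b)z)-(z)]$ reduces to a constant point of the toric part, of order prime to $p$. Discarding this torsion, we obtain an analytic map from the annulus to $\widehat J$,
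\[
\Phi(z)=\frac1{p-1}\sum_{b\in\F_p^\times}\chi^{-2}(b)\,[(\omega(b)z)-(z)].
\]
The image of $\Psi(E,\iota)$ in $\widehat J$ is $\sum_x\overline\chi(\langle x,\iota x\rangle)\Phi(z(x))$.

Let $\xi$ be an integral linear combination of the coordinates. It determines an invariant differential, and so a regular differential on $X_1(p)$. Let $\sum b_nz^n\,dz/z$ be the restriction to $I$ of the $\chi^2$-component of this differential.

Now write $t=pa$ with $|a|\le1$. Solving \eqref{formal}, the torsion point with leading term $z_0$ is $z_0U(a,z_0^{p-1})$, where $U(a,Y)$ is an integral power series. Modulo $(p,Y^p)$,
\begin{equation}\label{U}
U=1-aY+(\text{terms }a^iY^l\text{ with }i<l).
\end{equation}
Indeed, if terms of the last kind are ignored, \eqref{formal} becomes $U^{p^2-1}=1+aYU^{p-1}$.

\begin{lemma}\label{expand}
On the part $|a|\le1$ of $B^\pm$,
\[
\xi(\Psi(E,\iota))=-\overline\chi(\langle x,\iota x\rangle)\,z_0^{s(p+1)}\,C(a),
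\]
where $x$ is any non-zero torsion point and $z_0$ is its leading term. Here $C$ is an integral analytic function, whose reduction is the coefficient of $z^{s(p+1)}$ in
\[
\sum_n \frac{b_n}{n}\,z^n\,U(a,z^{p-1})^n,\qquad n=2s+i(p-1),\quad 0\le i\le s.
\]
\end{lemma}

\begin{proof}
By equivariance, $\xi(\Phi(z))=\sum\phi_nz^n$ with $n\equiv2s\pmod{p-1}$. This function is bounded by $1$ on the annulus, so $\ord\phi_n\ge\max(0,-n/(p-1))$. The invariant differential agrees with $d\xi$ up to terms of degree at least $p-1$. Hence $n\phi_n$ reduces to $b_n$ for $0<n<2sp$.

We evaluate at the torsion points, measuring valuations in units of $\ord z_0$. The terms with $n<0$ have valuation at least $p(p-1-2s)$. The non-linear terms of the group law have valuation at least $2sp$. Both exceed $s(p+1)$, so we may ignore these terms and add the values of $\xi$.

Multiplying $x$ by $c\in\F_{p^2}^\times$ multiplies $\langle x,\iota x\rangle$ by $c^{p+1}$, and multiplies $z_0$ by the Teichm\"uller lift of $c$. The sum over $x$ therefore retains only the powers $z_0^n$ with $n\equiv s(p+1)\pmod{p^2-1}$, each with a factor $p^2-1$.
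\end{proof}

In particular, the coordinates of $\Psi(P)$ and $\Psi(P')$ have valuation at least $s/(p-1)$. For $s>1$ such points form a torsion-free subgroup of $\widehat J$. So Proposition \ref{global} gives $\Psi(P)=\Psi(P')$ in $\widehat J$ in every case.

\subsection{Separating the Points}
Suppose first that $j(E_0)\in\F_p$. By Lemma \ref{local}, $P$ and $P'$ lie in the same disc. For $(m,s)=(1,1),(3,3),(2,3),(2,5)$ respectively, let $F$ be
\[
\frac{E_{p-1}}{j-j(E_0)},\qquad \Delta E_6^{(p-17)/6},\qquad \Delta E_6E_4^{(p-23)/4},\qquad \Delta E_6^3E_4^{(p-39)/4}.
\]
This is a cusp form of weight $p+1-2s$ that vanishes to order exactly $s-m$ at $E_0$. Choose $\xi$ to correspond to $F(q)\eta$. The first non-zero $b_n$ has $n=2s+(s-m)(p-1)\equiv s+m\pmod p$.

By \eqref{U}, the reduction of $C$ is a polynomial of degree $m$, with leading coefficient $\pm\binom{s+m}{m}b_n/n\neq0$. So $C$ has degree $m$ on the disc $|a|\le1$. It factors through the map from this disc to $X$, which also has degree $m$ onto its image. Thus $\xi\circ\Psi$ is injective on that image, and $P=P'$, a contradiction.

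Suppose next that $j_1=j(E_0)\notin\F_p$, so that $s=1$ and $p\ge37$. Then $P$ and $P'$ lie in discs of the same sign above $j_1$ and $j_1^p$. There are $\lfloor p/12\rfloor\ge3$ supersingular invariants other than $0$ and $1728$, so we may choose a third one, $j_0$. Let $\xi$ correspond to $\eta/(j-j_0)$. At both points $b_2=0$, so the reduction of $C$ is the constant $b_{p+1}$. If $\eta=(cz^{p+1}+\cdots)\,dz/z$, then the leading term of $\xi\circ\Psi$ is
\[
-\omega^{-1}(\langle x,\iota x\rangle)\,c\,z_0^{p+1}\cdot\frac1{j-j_0}.
\]
The first factor is the same on both discs. Indeed, the discs are related by an isogeny of degree $n$ prime to $p$, and this multiplies both $\langle x,\iota x\rangle$ and $\eta$ by $n$. The second factor takes different values at $j_1$ and $j_1^p$. This contradicts $\Psi(P)=\Psi(P')$.

Finally, let $(p,m)=(19,2)$. No newform in $S_2(\Gamma_0(N))$ with $N<389$ has analytic rank at least $2$ \cite{LMFDB}, so $\delta$ is torsion. The points $P$ and $P'$ lie in one open disc, given by $\ord(j-1728)>2p/(p+1)$, and both satisfy $\ord(j-1728)\ge2$. The Abel--Jacobi map based at $P'$ sends this disc to the formal group of a semistable model of $J$. By the Schwarz lemma, the coordinates of $[P-P']$, and so of $\delta$, have valuation at least $2/(p+1)>1/(p-1)$. Hence $\delta=0$ and $X$ is hyperelliptic. This is false, as $\mathrm{Aut}(X)=\langle w\rangle$ \cite{DLM} and $X_{ns}^+(19)$ has genus $8$.

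This proves Theorem \ref{main} for $17\le p\le67$.

\section{Quadratic Points on $X_{ns}(p)$ for $p\ge71$}

The argument has two main steps.
\begin{itemize}
\item Theta step: the heights of Hecke translates of $P$ and $\Pb$ satisfy a functional equation, and Kolyvagin--Logachev gives one further relation.
\item Positivity step: the local terms are sums over lattices, and their positivity makes the two relations incompatible.
\end{itemize}
An extra argument is needed when the curves underlying $P$ and $\Pb$ are isogenous. Throughout, $\gamma$ is Euler's constant, and for $u>0$ we put
\[
u_0=\frac{2\pi}p,\qquad \tilde u=\frac{u_0^2}u,\qquad \kappa=\frac{u_0^2}{u^2},\qquad \theta(u)=\sum_{k\ge1}e^{-uk^2},\qquad \beta(u)=\int_1^\infty e^{-us}\frac{ds}s .
\]

\subsection{Theta Step}
We sum over the places $v$ of a large number field $F$, with weights $[F_v:\Q_v]/[F:\Q]$. Put $\lambda_v=\frac1{12}\log^+|j|_v$ at finite places, and $\lambda_v=-\frac1{12}\log(y^6|\Delta(x+iy)|)>0$ at infinite places. Let
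\[
h=\sum_v\lambda_v(P),\qquad H(u)=2h+\frac12\log\frac{e^\gamma p^2u}{8\pi^2}.
\]

For finite $v$, let $\mu_v$ be the pullback under $j$ of the Dirac measure at the Gauss point, scaled to have mass $1$. Let $g_v$ be the Green function of $\mu_v$ on the Berkovich curve, normalised to have mean zero. For $v\nmid p$ this is the intersection pairing on the smooth model. For every finite $v$, the function $g_v(j^*a,\cdot)$ is pulled back from the intersection pairing on the $j$-line. For non-cuspidal $Q$ and $R$, define
\[
G_v(u;Q,R)=\sum_{n\ge1}e^{-un}g_v(Z_nQ,R)+12c(u)\big(\lambda_v(Q)+\lambda_v(R)\big),\qquad c(u)=\frac1{4p^2u}-\frac1{24}.
\]

For infinite $v$, let $L(Q,R)$ be the rank $4$ lattice of homomorphisms of real tori that commute with $\iota$. Give both tori area $1$ and write $\alpha(z)=\alpha^+z+\alpha^-\overline z$. Then $\deg\alpha=|\alpha^+|^2-|\alpha^-|^2$, and we put $\|\alpha\|^2=|\alpha^+|^2+|\alpha^-|^2$. Define
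\[
G_v(u;Q,R)=\frac14\sum_{0\ne\alpha\in L(Q,R)}e^{-u\deg\alpha}\beta(2u|\alpha^-|^2)-\frac{\lambda_v(Q)+\lambda_v(R)}2-\frac14\log\frac{e^\gamma p^2u}{8\pi^2}.
\]

For $Q\in\{P,\Pb,wP,w\Pb\}$, let $\Theta_Q(u)=\sum_vG_v(u;Q,P)$. Any logarithmic singularity at $R=P$ is removed using one local parameter at all places, as in \cite{Gr1}. By the product formula, the choice of parameter does not matter.

\begin{proposition}\label{relations}
We have
\begin{gather}
\Theta_Q(u)+\kappa\,\Theta_{wQ}(\tilde u)=0,\label{FE}\\
\sum_{Q\in\{P,\Pb\}}\int_{u_0}^\infty\big(\Theta_Q(u)-\Theta_{wQ}(u)\big)\,du=0.\label{LV}
\end{gather}
\end{proposition}

\begin{proof}
Let $v$ be infinite. As a function of $R$, the quantity $f=|\alpha^-|^2$ has hyperbolic Laplacian $2f+\deg\alpha$, and $|\nabla f|^2=f(f+\deg\alpha)$. So, apart from point masses along the $Z_nQ$, the Laplacian of $G_v$ is
\begin{equation}\label{lap}
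\frac14\sum_{\alpha\in L(Q,R)}\big(2u|\alpha^+|^2-1\big)e^{-u\|\alpha\|^2}.
\end{equation}
The dual of $L(Q,R)$ for the degree form is $p^{-1}L(wQ,R)$. By Poisson summation, the expressions \eqref{lap} cancel in
\[
\mathcal G_v(R)=G_v(u;Q,R)+\kappa\,G_v(\tilde u;wQ,R).
\]

Let $R$ tend to a cusp, taking means over horocycles. Only those $\alpha$ with image in the short circle of the target contribute. They are divisible by $p$, and have $|\alpha^-|^2=p^2|az_Q+b|^2/(4y_Qy_R)$ with $a,b\in\Z$. Kronecker's limit formula says that, as $s\to0$,
\[
\sum_{(a,b)\ne0}\beta\big(\pi s|az_Q+b|^2/y_Q\big)=\frac1s+\log\frac{e^\gamma s}{4\pi}+2\lambda_v(Q)+o(1).
\]
Taking $s=p^2u/(2\pi y_R)$ gives $G_v=c(u)\log|j(R)|+o(1)$, with no constant term.

Put $Z(u;Q)=\sum e^{-un}Z_nQ+c(u)j^*\infty$ and $Z=Z(u;Q)+\kappa Z(\tilde u;wQ)$. We have shown that $Z$ has degree zero, and that $\mathcal G_v$ is a N\'eron function for $Z$ at every place. Let $\xi$ be the average of the cusps. The value $\mathcal G_v(\xi)$, regularised with $1/j$, is zero at infinite places. At finite places it is $12\lambda_v(Q)\deg Z/\deg j=0$. N\'eron's formula \cite{Gr1} now identifies the left side of \eqref{FE} with minus the N\'eron--Tate pairing of $Z$ and $P-\xi$. The class of $Z$ is
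\[
\sum_{p\nmid n}\big(e^{-un}+\kappa e^{-\tilde un}w\big)T_n[Q-\xi].
\]
This operator vanishes on each newform, by its transformation law under the Fricke involution. This proves \eqref{FE}.

The infinite sums cause no difficulty here. The Green functions are bounded below and the heights of the $Z_nQ$ grow polynomially, which gives absolute convergence. At infinite places the functions are locally superharmonic up to smooth terms, so identities of distributions hold pointwise.

For \eqref{LV} we use instead the local functions
\[
\sum_{Q\in\{P,\Pb\}}\int_{u_0}^\infty\big(G_v(u;Q,R)-G_v(u;wQ,R)\big)du.
\]
In \eqref{lap}, write $2u|\alpha^+|^2-1=(u\|\alpha\|^2-1)+u\deg\alpha$. The first part integrates to $u_0e^{-u_0\|\alpha\|^2}$, and cancels between $Q$ and $wQ$ by Poisson summation. The second part cancels between $P$ and $\Pb$, because complex conjugation preserves $\|\alpha\|$ and negates $\deg\alpha$. So these are N\'eron functions, with value zero at the cusps, for a divisor of class
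\[
\sum_{p\nmid n}\frac{e^{-u_0n}}n\,T_n\delta .
\]
On a newform $f$ with $w=-1$, this operator is $\frac12L(f,1)$. By Kolyvagin--Logachev the class is zero in $J(\Q)\otimes\R$, and \eqref{LV} follows.
\end{proof}

\subsection{The Local Terms}
By a \emph{mixture} of functions we mean an integral of them against a positive measure. Put $\epsilon_p=p\log p/(p^2-1)$.

\begin{proposition}\label{structure}
There are functions $N_Q\ge0$ and $N_Q'=N'_{wQ}\ge0$, coming respectively from degrees prime to $p$ and divisible by $p$, such that
\[
\Theta_Q(u)=N_Q(u)+N_Q'(u)-\tfrac12H(u)\sum_{\alpha\in\Hom(Q,P)}e^{-u\deg\alpha}.
\]
\begin{enumerate}
\item $N_{\Pb}$ is a mixture of the functions $\sum_{k\geq1,\ p\nmid k}e^{-urk^2}$ with $r\ge1$.
\item For some $0\le b\le12h$, the function $N_P-\sum_{d\geq 1,\ p\nmid d}(bd/p+\epsilon_p)e^{-ud^2}$ is a mixture of functions $e^{-ur}$ with $r>p$ and of functions
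\begin{equation}\label{binary}
\sum_{\substack{a\in\Z,\ k\ge1\\ p\,\nmid\,(2a+kD)^2-k^2D}}e^{-u((a+kD/2)^2+k^2\rho^2)} .
\end{equation}
Here $D\equiv0,1\pmod4$ is not a non-zero square modulo $p$, and $\rho>0$ satisfies $\rho^2\ge|D|/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
The terms of the $G_v$ outside the series add up to $-\frac12H(u)$, together with a non-negative term coming from $1/(4p^2u)$, which we put in $N'_Q$.

Choose invariant differentials $\nu_Q,\nu_P$ of discriminant $1$. For $0\ne\alpha\in\Hom(Q,P)$, let $\pi_\alpha$ be a parameter at $P$ whose differential is the Kodaira--Spencer image of $\nu_P\otimes\widehat\alpha^*\nu_Q$. We use $\pi_\alpha$ to remove the singularity caused by $\pm\alpha$. We call the resulting coefficient of $e^{-u\deg\alpha}$ the \emph{improper term}.

\emph{Good reduction, $v\nmid p$.} A non-zero homomorphism $\alpha$ between the reductions lifts along a divisor $f_\alpha=0$ in the deformation space, and $g_v(Z_nQ,\cdot)=-\frac12\sum_{\deg\alpha=n}\log|f_\alpha|$ \cite{GK}. If $\alpha\in\Hom(Q,P)$, then $df_\alpha$ is a unit multiple of $d\pi_\alpha$ by Grothendieck--Messing theory, so the improper term is zero. The other $\alpha$ contribute
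\begin{equation}\label{good}
\frac12\int_0^\infty\sum_{\alpha\in M_s\setminus\Hom(Q,P)}e^{-u\deg\alpha}\,ds,
\end{equation}
where $M_s$ is the lattice of homomorphisms $Q\to P$ modulo the ideal $\{|x|_v\le e^{-s}\}$.

\emph{Multiplicative reduction.} The $g_v$ vanish unless both curves are Tate curves. In that case \eqref{tate} gives, for $p\nmid n$,
\[
g_v(T_nQ,P)=-\sum_{ad=n,\ ak_P=dk_Q}\log|r_Q^a-r_P^d|.
\]
Since $|d\pi_\alpha|=|q_Qq_P|^{1/12}|d\cdot dq/q|$, the improper term is $-\lambda_v(Q)-\lambda_v(P)-d\log|r_P|$. We put the last summand in $N_Q$. For $Q=P$ it produces $bd/p$, while the terms with $a\ne d$ have $n>p$. Degrees divisible by $p$ are treated in the same way, with $q$ in place of $r$.

\emph{Places above $p$.} The boundary point of the disc $B$ has a single preimage in $X$, corresponding to the Drinfeld component of \cite{EP}. The Green function of this preimage is $1/p(p-1)$ times a pullback from the $j$-line. The Green function of a point of $B^\pm$ is obtained by adding that of the disc $B^\pm$. With $f_\alpha$ defined in level one, it follows that for $p\nmid n$,
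\[
g_v(T_nQ,P)=\frac12\sum_{\deg\alpha=n}\Big(\frac{\log p}{p^2-1}-\sigma\Big(\log|f_\alpha(P)|+\frac{p\log p}{p+1}\Big)\Big).
\]
Here $\sigma=1$ if $Q$ and $P$ have the same sign, and $\sigma=0$ otherwise. Lemma \ref{local} gives $|f_\alpha(P)|\le1/p$. So for $\sigma=1$ we obtain the level one version of \eqref{good}, integrated over $s\ge\log p-\epsilon_p$, and the improper term is $\epsilon_p-\log p$. We put $\epsilon_p$ in $N_Q$. For $\sigma=0$ we obtain a positive multiple of a single lattice sum. For $p\mid n$ the pairing comes from level one, and the improper term is $-\log p$, as $d\pi_{p\alpha}=p\,d\pi_\alpha$.

\emph{Infinite places.} Near $P$ we have $|\alpha^-|\sim e^{\lambda_v(Q)+\lambda_v(P)}|\pi_\alpha|/4\pi$. Since $\beta(x)=-\log(e^\gamma x)+o(1)$, the improper term is
\[
-\lambda_v(Q)-\lambda_v(P)-\tfrac12\log(e^\gamma u/8\pi^2).
\]
The other $\alpha$ contribute $\frac14\int_1^\infty\sum_\alpha e^{-uq_s(\alpha)}\,ds/s$. Here $q_s(\alpha)=\deg\alpha+2s|\alpha^-|^2$ is a positive definite form with $q_s\ge|\deg|$.

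What remains of the improper terms adds up to $-H(u)$, which gives the stated formula. For (1), we split each lattice into lines. At a multiplicative place, the pair $(ka,kd)$ has weight $kc-\log|1-x^k|$ with $c>0$ and $|x|\le1$. As a function of $k$ this is a mixture of indicator functions of subgroups, since $k=\sum_{e\mid k}\varphi(e)$.

For (2), we split each lattice into the saturated planes $\Z+\Z\alpha$, and let $D$ be the discriminant of $\alpha$. It is not a non-zero square modulo $p$, because $\alpha$ either commutes with $\iota$ or lies in a quaternion algebra ramified at $p$.
\end{proof}

\subsection{Positivity Step}
We fix $u_1=0.0885$, $u_2=0.04$, and $u_3=1/8$. Note that $u_0\le u_1$, as $p\ge71$. We will use Jacobi's formulae
\[
\theta(u)=\tfrac12\sqrt{\pi/u}-\tfrac12+\sqrt{\pi/u}\,\theta(\pi^2/u),\qquad
\theta_1(u):=\sum_{k\ge1}\frac{e^{-uk^2}}{k^2}=\frac{\pi^2}6-\sqrt{\pi u}+\frac u2+O(e^{-\pi^2/u}).
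\]
We do not display the terms $\theta(\pi^2/u)$ for $u\le1/4$, or terms with a factor $e^{-p^2u}$ for $p^2u\ge200$. They cause relative errors below $10^{-10}$, which the final inequalities easily absorb.

\begin{lemma}\label{tails}
We have
\[
\int_{u_3}^\infty N_{\Pb}\le0.539\,N_{\Pb}(u_3),\qquad \int_{u_1}^\infty N_P\le0.098\,N_P(u_2)+0.0494\,h+0.047 .
\]
\end{lemma}

\begin{proof}
For the first inequality we need $\theta_1(r/8)\le0.539\,r\,\theta(r/8)$ for $r\ge1$. For $r\ge2$ this holds term by term. On $[1,2]$ the left side decreases and the right side increases. At $r=1$ they are $1.0807\ldots$ and $1.0815\ldots$.

For the second, let $\phi(r)=e^{-u_1r}/r-0.098e^{-u_2r}$, which is negative for $r\ge2.7^2$. We have $\sum d\phi(d^2)<0.292$ and $\sum\phi(d^2)<0.777$, and these account for the last two terms. It remains to show that \eqref{binary} becomes negative when each $e^{-ur}$ is replaced by $\phi(r)$. We may assume that $\rho\le2.7$. Poisson summation gives
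\begin{gather*}
\sum_{a\in\Z}\frac{e^{-u(c^2(a+x)^2+y^2)}}{c^2(a+x)^2+y^2}=\frac\pi{cy}\Big(\erfc(y\sqrt u)+2\sum_{l\ge1}e_l\cos2\pi lx\Big),\\
\sum_{k\ge1}\frac{\erfc(ks)}k\le\frac\gamma2-\log2s+\frac s{\sqrt\pi},
\end{gather*}
where the $e_l$ are decreasing and $0<e_l\le e^{-2\pi ly/c}$.

Suppose that $D\ne0$. Then $\rho\ge\sqrt3/2$ and $|D|<p$, so the only omitted terms have $p\mid a$ and $p\mid k$. We sum over $a$ first. The cosine series is negative when $kD$ is odd, and $k\rho\ge1$ otherwise. After multiplying by $\rho/\pi$, these series contribute at most $0.004$, and the whole sum is at most
\[
(0.812-\log\rho+0.168\rho)-(1.225-0.139\rho).
\]
This is convex, and negative at both $\rho=\sqrt3/2$ and $\rho=2.7$.

Suppose that $D=0$. Then $a\ne0$, and by symmetry we may take $a\ge1$. We sum over $k$ first. After multiplying by $2\rho/\pi$, the cosine series contribute at most $0.09\rho$, and removing $k=0$ saves $\rho\theta_1(u_1)/\pi$. The sum is at most
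\[
(0.976+0.09\rho-0.369\rho)-(1.086-0.123\rho)<0.\qedhere
\]
\end{proof}

Let $n$ be the least degree of an isogeny between the curves underlying $P$ and $\Pb$. If there is none, put $n=\infty$ and $\theta(nu)=0$. By Lemma \ref{local}, a minimal isogeny lies in $\Hom(P',P)$. So $p\nmid n$ and $n\ge2$, and the groups $\Hom(Q,P)$ for $Q=P,wP,P',\Pb$ have generators of degrees $1,p^2,n,p^2n$. Equation \eqref{FE} and Proposition \ref{structure} now give, for $\min(u_0,u_2)\le u\le u_3$,
\begin{align}
N_P(u)+N'_P(u)&\le\big(\tfrac12+\theta(u)\big)H(u)+\tfrac12\kappa H(\tilde u),\label{bP}\\
N_{\Pb}(u)+N'_{\Pb}(u)&\le\tfrac12H(u)+\big(\tfrac12+\theta(n\tilde u)\big)\kappa H(\tilde u).\label{bPb}
\end{align}
Put $T=u_1/u_0\ge1$ and $H_1=H(u_1)=2h+\log T+1.1544\ldots$.

\begin{proposition}\label{ineq}
The degree $n$ is finite. If $n\ge8$, then
\[
2.28\,H_1/n\ge0.3(1-T^{-2})H_1+0.92 .
\]
\end{proposition}

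\begin{proof}
Write \eqref{LV} as $I_P+I_{\Pb}=0$. Dropping $N_{wP}$, we have $I_P\le\int_{u_0}^\infty(N_P-\theta H)$. By \eqref{bP},
\[
\int_{u_0}^{u_1}(N_P-\theta H)\le\tfrac12u_1(1-T^{-2})H_1,\qquad N_P(u_2)\le(4.4312+2.4476\,T^{-2})H_1 .
\]
For the second bound we used $H(u_2)=H_1-c$ and $H(\tilde u_2)\le H_1+c$, where $c=\frac12\log(u_1/u_2)$. Also
\[
\int_{u_1}^\infty\theta H=\theta_1(u_1)H_1+\frac12\sum_{k\ge1}\frac{\beta(u_1k^2)}{k^2}\ge1.1618H_1+1.08 .
\]
Together with Lemma \ref{tails} and $2h\le H_1$, these give
\[
I_P\le(-0.658+0.196\,T^{-2})H_1-1.03 .
\]

For $I_{\Pb}$ we drop $N_{P'}$, and use \eqref{bPb} on $[u_0,u_3]$ and Lemma \ref{tails} beyond it. On this interval $H(\tilde u)\le H(u)\le H_1+0.173$. We obtain
\[
I_{\Pb}\le(0.332+0.104\,T^{-2})H_1+0.08+\mathcal E,\qquad \mathcal E=\int_x^\infty\theta(nu)H(u)\,du+4.312\,x\,\theta(nx)H(x),
\]
where $x=\tilde u_3<u_1$. Adding the two bounds, we find that $\mathcal E\ge0.3(1-T^{-2})H_1+0.95$. In particular $n$ is finite.

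The function $\theta_1(y)+4.312\,y\,\theta(y)$ is less than $2.28$ for $y\le1$ by Jacobi's formulae, and it decreases for $y\ge1$. Hence
\[
\mathcal E\le\frac{2.28H_1}n+\frac1{2n}\sum_{k\ge1}\frac{\beta(nu_1k^2)}{k^2}.
\]
The last term is less than $0.03$ for $n\ge8$.
\end{proof}

\subsection{Isogenous Conjugates}
We now know that $P'$ lies in the support of $T_nP$. We use this to bound $h$.

\begin{lemma}\label{integral}
The invariant $j(P)$ is integral.
\end{lemma}

\begin{proof}
Suppose that $|j(P)|_v>1$ with $v\mid\ell$. Then $\ell\ne p$, and $P,P'$ are Tate points $(k,r),(k',r')$ with $\zeta,r,r'\in K_v$. In particular $\ell\equiv\pm1\pmod p$, so $\ell>p$.

For each odd $\chi$ with $\chi^2\ne1$, take $g$ as in Lemma \ref{nonvan}, and let $\Omega_\chi=\Psi^*(g\,dq/q)$. This differential is $v$-integral and anti-invariant under $w$. Its $v$-adic integral vanishes on $J(\Q)$, so $\int_{P'}^P\Omega_\chi=0$. Integrals between cusps vanish too, by Manin--Drinfeld.

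The first coefficient of $\Omega_\chi$ at the cusp $k$ comes from the torsion points $\zeta^br$ and their multiples. The Fricke pseudo-eigenvalue of $g$ is a unit away from $p$. So this coefficient is a $v$-adic unit times
\[
\sum_{b\in\F_p}\overline\chi(b^2-e)\zeta^b=\sum_{x\in\F_p^\times}\overline\chi(x)f(x),\qquad\text{where } e=\varepsilon/k^2,\quad f(x)=\sum_{b^2=e+x}\zeta^b .
\]
If all these sums vanished modulo $v$, then $f(x)-f(-x)$ would be a multiple of the Legendre symbol modulo $v$. But there are at least $(p-5)/4$ values of $x$ for which $e+x$ is a non-zero square $b^2$ and $e-x$ is a non-square. They give distinct values $\zeta^b+\zeta^{-b}$. So at any given cusp, some $\Omega_\chi$ has a unit as first coefficient.

Its primitive is then an isometry on the $K_v$-points of that residue disc. Applying this at both cusps gives $|r|=|r'|$. By \eqref{tate} we have $k=k'$, and then $r=r'$. This contradicts $P\ne P'$.
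\end{proof}

\begin{lemma}\label{runge}
We have $2h\le\frac\pi3\sqrt n-\frac12\log n+0.001$.
\end{lemma}

\begin{proof}
Write $E=\C/(\Z+\Z z)$, with $z=x+iy$ in the standard fundamental domain. The minimal isogeny followed by complex conjugation is a map $z'\mapsto\mu\overline{z'}$ of $E$, where $\mu\in\Z+\Z z$ and $|\mu|^2=n$. If $\mu\notin\Z$, then $y\le\sqrt n$.

If $\mu=\pm m$ with $m\ge2$, then $\langle1/m\rangle$ lies in the cyclic kernel, and so is $K$-rational. By Lemma \ref{integral}, $m^{12}\Delta(mz)/\Delta(z)$ is a non-zero integer of $K$. Its absolute value is at least $1$, which forces $y\le2\le\sqrt n$.

Finally, $2h\le\pi y/3-\log y-4\sum_l\log(1-e^{-2\pi ly})$. This convex function takes its maximum on $[\sqrt3/2,\sqrt n]$ at the right endpoint.
\end{proof}

If $n\ge8$, Lemma \ref{runge} gives $2.28H_1/n\le0.88+0.285\log T$. Since $(1-T^{-2})(1+\log T)\ge\log T$, this contradicts Proposition \ref{ineq}.

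We are left with $2\le n\le7$. Here we use the intersections forced by Frobenius. Let $\ell\ne p$ be prime, and let $\chi_K$ be the quadratic character of $K$. By the Eichler--Shimura congruence, $P$ meets $T_\ell P$ above $\ell$ if $\ell$ splits, meets $T_\ell\Pb$ if $\ell$ is inert, and meets both if $\ell$ ramifies. So in \eqref{good}, summed over $v\mid\ell$, the coefficient of $e^{-u\ell}$ is at least $\frac12(1\pm\chi_K(\ell))\log\ell$. The sign is $+$ for $Q=P$ and $-$ for $Q=\Pb$.

For $Q=\Pb$, the multiples of a pair $\pm\alpha$ of degree $\ell$ contribute $\theta(\ell u)$. For $Q=P$, a quadratic order of discriminant $-4\rho^2$ contains at most $2m$ such pairs, where $m=\lfloor\sqrt\ell/\rho\rfloor$. It contributes $\sqrt{\pi/u}\,\theta(\rho^2u)\ge m\sqrt{\pi/u}\,\theta(\ell u)$. We divide \eqref{bP} by $\frac12\sqrt{\pi/u}$ and add \eqref{bPb}, obtaining
\begin{equation}\label{frob}
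\sum_{\ell\ne p}\theta(\ell u)\log\ell\le\tfrac32H(u)+\Big(\sqrt{u/\pi}+\tfrac12+\theta(n\tilde u)\Big)\kappa H(\tilde u).
\end{equation}

Suppose that $T\le15$, and take $u=u_1$. The primes $\ell\le37$ already make the left side greater than $9$. The right side is at most
\[
\tfrac32(A_n+\log T)+\big(0.168+2.98/\sqrt n\big)A_n/T,
\]
where, by Lemma \ref{runge}, $A_n=2.30,2.43,2.56,2.70,2.83,2.96$ for $n=2,\dots,7$. This is convex in $\log T$, and less than $8.9$ at both $T=1$ and $T=15$.

Suppose that $T>15$, so that $p>1000$, and take $u=u_0$. We have $\sum_{\ell\le x}\log\ell\ge0.84x$ for $x\ge101$ \cite{RS}, so the primes $\ell\le1/u_0$ make the left side at least $0.049p$. The right side is at most $(0.83+\frac12\log p)(1.55+\frac14\sqrt p)$, which is smaller.

In both cases \eqref{frob} fails. This completes the proof of Theorem \ref{main}.

\section{Concluding Remarks}

By Theorem \ref{main}, finding the quadratic points on $X_{ns}(p)$ for $p\ge7$ is the same problem as finding $X_{ns}^+(p)(\Q)$. Our argument says nothing about the latter, since $\delta=0$ for a non-exceptional point.

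It is natural to ask the same question for composite levels and for points of higher degree. We expect the identities of Section 4.1 to extend to both settings. The main new difficulties would be the local terms at small primes dividing the level, and the possibility of many isogenous conjugates.

\end{document}
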